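\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\T{{\mathbb T}}
\def\MM{{\mathfrak M}}
\def\PP{{\mathcal P}}
\def\GG{{\mathcal G}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[An explicit isomorphism for Jacobi forms of index $D_{2n+1}$]
{An explicit integral isomorphism between Jacobi forms of index $D_{2n+1}$ and elliptic modular forms of level $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F50; Secondary 11F33, 11F37, 11F67}

\begin{document}

\begin{abstract}
Hayashida proved Mocanu's conjecture that Jacobi forms of index $D_{2n+1}$ are isomorphic, as a Hecke module, to a space of elliptic modular forms of level $2$. We strengthen this theorem as follows.
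(i) A single lift, attached to the first Fourier coefficient, is an isomorphism in every weight, and it is an isomorphism over $\Z_{(2)}$.
(ii) For every odd prime $\ell$, no isomorphism over $\Z_{(\ell)}$ exists in large weight.
(iii) For any even positive-definite lattice of odd rank, a finite set of lifts, independent of the weight, is jointly injective on Jacobi cusp forms.
As applications, a newform of $2$-power level, trivial character and root number $+1$ has non-zero central value, and the first non-vanishing quadratic twist of a newform is bounded in terms of the odd part of the level alone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Skoruppa and Zagier \cite{SZ} identified the Hecke module of Jacobi forms of integer index with a space of elliptic modular forms. A partial extension to matrix index is due to Yamana \cite{Ya}. For the root lattices $D_r$ of odd rank, the full analogue was conjectured by Mocanu \cite{Mo} and proved by Hayashida \cite{Ha}.

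In \cite{SZ} and \cite{Ha} the isomorphism comes from a comparison of Hecke eigenvalues. Both papers also give explicit lifts, indexed by discriminants. However, such a lift annihilates every eigenform whose Fourier coefficient at the given discriminant is zero. In \cite{SZ} a linear combination of lifts, depending on the weight, is shown to be bijective. The bijectivity of the lifts is not treated in \cite{Ha}.

Our first objective is to show that for $D_r$ one fixed lift is bijective in all weights. The second is to find the primes at which the isomorphism is integral in all weights. The third is to obtain a statement, again uniform in the weight, for arbitrary lattices of odd rank.

\subsection{Isomorphisms}\label{ss:iso}
Let $r\in\{1,3,5,7\}$. The other odd ranks reduce to these \cite[Cor.~2.8]{Ha}. For $k\ge2$ we put
\[
 w:=k+\tfrac{r+1}2,\qquad s:=8-r,\qquad
 \MM_{k,r}:=M_{2k}^{\mathrm{new},\epsilon_2}(2)\oplus M_{2k}^{\epsilon_1}(1),
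\]
where $\epsilon_2=-\leg{-8}{r}$ and $\epsilon_1=-\leg{-4}{r}$ prescribe the sign of the functional equation. Hayashida's theorem \cite[Thm.~1.1]{Ha} is the isomorphism
\begin{equation}\label{id:Ha}
 J_{w,D_r}\cong\MM_{k,r}
\end{equation}
of modules over the Hecke operators at the odd primes.

Let $c(n,x)$ denote the Fourier coefficients of $\phi\in J_{w,D_r}$, and let $v_1=(\frac12,\dots,\frac12)\in D_r^\sharp$. We write
\[
 A_\phi(8n-r):=c(n,v_1).
\]
These numbers determine $\phi$ (Lemma~\ref{lem:structure}), and the first of them is $A_\phi(s)$. For a positive squarefree $d\equiv s\bmod 8$ put $d^*=\leg{-4}{d}d$. We define $S_d(\phi)$ to be the unique element of $\MM_{k,r}$ whose $n$-th Fourier coefficient is
\begin{equation}\label{id:lift}
 \sum_{t\mid n}\leg{d^*}{t}\leg{-4}{n/t}^{w}t^{k-1}A_\phi\!\left(\frac{dn^2}{t^2}\right)
\end{equation}
for every odd $n$ (see \S\ref{sec:main}). For odd $w$ this is the map of \cite[Thm.~1.9]{Ha}.

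For a subring $R\subset\C$ we set
\begin{align*}
 J_{w,D_r}(R)&:=\{\phi\in J_{w,D_r} : A_\phi(N)\in R\text{ for all }N\},\\
 \MM_{k,r}(R)&:=\{f\in\MM_{k,r} : a_f(n)\in R\text{ for all odd }n\}.
\end{align*}
If $w$ is odd, these conditions say that all Fourier coefficients lie in $R$. If $w$ is even, only the indicated coefficients are restricted. Finally, let $\PP$ be the set consisting of
\begin{itemize}
\item[$\cdot$] the number $1$,
\item[$\cdot$] the primes $d\equiv3,5\bmod 8$,
\item[$\cdot$] the positive squarefree $d\equiv7\bmod8$ for which the class number $h(-8d)$ is congruent to $4$ modulo $8$.
\end{itemize}
Since $h(-56)=4$, the set $\PP$ contains $1,3,5,7$.

\begin{theorem}\label{thm:main}
Let $d\equiv s\bmod 8$ be positive and squarefree.
\begin{itemize}
\item[(i)] Suppose that $d\in\PP$, for example that $d=8-r$. Then for every $k\geq2$ the map
\[
 S_d : J_{k+\frac{r+1}2,D_r}\longrightarrow M_{2k}^{\mathrm{new},\epsilon_2}(2)\oplus M_{2k}^{\epsilon_1}(1)
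\]
is an isomorphism of Hecke modules. Moreover, it maps $J_{w,D_r}(\Z_{(2)})$ onto $\MM_{k,r}(\Z_{(2)})$.
\item[(ii)] If $d\notin\PP$ and $J_{w,D_r}\neq0$, then $S_d$ does not map $J_{w,D_r}(\Z_{(2)})$ onto $\MM_{k,r}(\Z_{(2)})$.
\end{itemize}
\end{theorem}

In particular, every Hecke eigenform of index $D_r$ can be normalized by $c(1,v_1)=1$, just as an elliptic newform can be normalized by $a(1)=1$. Some condition on $d$ is needed even over $\C$. The coefficient of $q^{429}$ in $\eta(8\tau)^{15}$ is zero, as Newman found (see \cite{Se}), so $S_{429}$ vanishes for $(r,k)=(3,7)$.

The prime $2$ in Theorem~\ref{thm:main} cannot be replaced by any other prime, whichever map is used.

\begin{theorem}\label{thm:odd}
Let $\ell$ be an odd prime. For all sufficiently large $k$, the Hecke modules $J_{w,D_r}(\Z_{(\ell)})$ and $\MM_{k,r}(\Z_{(\ell)})$ are not isomorphic.
\end{theorem}

\subsection{Arbitrary lattices of odd rank}
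Let $L$ be an even positive-definite lattice of odd rank $r$ with quadratic form $\beta$, and again put $w=k+\frac{r+1}2$. We write $C_\phi(D,\mu)=c(n,x)$, where $D=n-\beta(x)$ and $\mu=x+L\in L^\sharp/L$. To each pair $(D,\mu)$ belongs the lift
\[
 S_{D,\mu}(\phi):=\sum_{(n,\,2\det L)=1}C_{\phi|T(n)}(D,\mu)\,q^n .
\]

\begin{theorem}\label{thm:lattice}
\begin{itemize}
\item[(i)] There is a constant $B(L)$ with the following property. For every $k\ge1$, every non-zero Hecke eigenform $\phi\in J^{\mathrm{cusp}}_{w,L}$ has a coefficient $C_\phi(D,\mu)\ne0$ with $D\le B(L)$. Hence the finitely many lifts $S_{D,\mu}$ with $D\le B(L)$ are jointly injective on $J^{\mathrm{cusp}}_{w,L}$ for every $k\geq1$.
\item[(ii)] Let $\det L$ be a power of $2$, let $\phi\in J_{w,L}$ be a Hecke eigenform, and let $d\in\PP$ and $j\in\Z$. If $C_\phi(2^jn,\mu)\neq0$ for some $n\equiv d\bmod8$, then $C_\phi(2^jd,u\mu)\ne0$ for some odd $u$.
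\end{itemize}
\end{theorem}

Multiplication by powers of $\Delta=\eta^{24}$ shows that the bound in (i) fails for forms that are not eigenforms. A complex vector space of finite dimension is not a countable union of hyperplanes. So (i) also shows that, for each integer index, one linear combination of lifts realizes the Skoruppa--Zagier isomorphism on cuspidal newforms in all weights at once. We do not know whether a single lift suffices for general $L$, and we have not made $B(L)$ explicit.

\subsection{Application to central values}
For a newform $f$ and a fundamental discriminant $D$ (we allow $D=1$), let $f\otimes\chi_D$ be the newform attached to the quadratic twist.

\begin{theorem}\label{thm:L}
Let $f$ be a cuspidal newform of weight $2k\ge2$, trivial character and level $2^aM$, where $a\ge0$ and $M$ is odd.
\begin{itemize}
\item[(i)] Suppose that $M=1$ and that the odd part of $|D|$ lies in $\PP$. If $f\otimes\chi_D$ has root number $+1$, then $L(f\otimes\chi_D,k)\neq0$.
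\item[(ii)] In general, $L(f\otimes\chi_D,k)\ne0$ for some $D$ with $|D|$ bounded in terms of $M$ alone.
\end{itemize}
\end{theorem}

The bound in (ii) does not involve the weight, unlike the analytic bounds for the first non-vanishing twist (cf.\ \cite{HK}). For even $w$, the maps $S_{d_0}$ of \cite[Thm.~1.8]{Ha} are attached to even discriminants, and Theorem~\ref{thm:L} applies to them.

\begin{cor}\label{cor:even}
Let $w$ be even, $k\ge2$, and let $(-1)^kd_0$ be a fundamental discriminant with $d_0=4d$ or $8d$, $d\in\PP$. Then Hayashida's map $S_{d_0}:J_{w,D_r}\to\MM_{k,r}$ is an isomorphism. In particular, this holds for $d_0=8$.
\end{cor}

\subsection{Earlier work and method}
The closest earlier result is that of Jin \cite{Ji}. For eigenforms of level one he proves that $L(f\otimes\chi_D,k)\neq0$ for $D=1,5,13,29$ if $k$ is even, and for $D=-3,-11,-19$ if $k$ is odd. These cases of Theorem~\ref{thm:L}(i) are therefore his, and so in substance is the injectivity of the corresponding $S_d$ on cuspidal oldforms. From his work we take the idea of restricting a form of half-integral weight to one residue class and then reducing it modulo $2$. The Shimura lift modulo $2$ is also combined with the theory of Nicolas and Serre \cite{NS1,NS2} in \cite{Pr}, again at level one. For an individual form, Tunnell \cite{Tu} already deduced non-vanishing from the parity of coefficients.

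Our proofs rest on the fact that, modulo $2$, the operator $T(p^2)$ of half-integral weight is the square of the operator $T_p$ of integral weight. An eigenform thus reduces into a finite-dimensional space which does not depend on the weight. At $2$-power level this space has dimension one in each odd class modulo $8$, and the index $D_r$ singles out one such class. We use \eqref{id:Ha} as an input.

In Section~\ref{sec:Jacobi} we pass from Jacobi forms to forms of half-integral weight, and in Section~\ref{sec:mod2} we study the latter modulo $2$. Section~\ref{sec:main} contains the proofs of Theorems~\ref{thm:main} and \ref{thm:lattice}, and Section~\ref{sec:odd} that of Theorem~\ref{thm:odd}. The central values are treated in Section~\ref{sec:L}.

\section{Jacobi forms of lattice index}\label{sec:Jacobi}

\subsection{Hecke operators}
We use the definitions of \cite[\S2]{Ha}. Let $L$ have odd rank $r$ and let $w=k+\frac{r+1}2$. A form $\phi\in J_{w,L}$ has the theta decomposition
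\[
 \phi=\sum_{\mu\in L^\sharp/L}h_\mu\theta_\mu,\qquad h_\mu=\sum_DC_\phi(D,\mu)q^D .
\]
For a prime $p\nmid2\det L$ we write $T(p)$ for the operator $T^J(p)$ of \cite[Lemma~2.6]{Ha}. It is given by
\begin{multline}\label{id:HeckeJ}
 C_{\phi|T(p)}(D,\mu)=C_\phi(p^2D,p\mu)
 +\leg{(-1)^{w+k}\,2D\det L}{p}p^{k-1}C_\phi(D,\mu)\\
 +p^{2k-1}C_\phi(D/p^2,p^{-1}\mu).
\end{multline}
The operators $T(n)$ are obtained from these by the usual recursions of weight $2k$. They span over $\Z$ the ring generated by the $T(p)$.

\subsection{Modular forms of half-integral weight}\label{ss:half}
Let $4\mid N$, and let $M_{k+\frac12}(N,\chi)$ and $S_{k+\frac12}(N,\chi)$ be Shimura's spaces \cite{Sh}. For $a\in\Q^\times$ let $\chi_a$ be the character of $\Q(\sqrt a)$. If $g=\sum c(n)q^n\in M_{k+\frac12}(N,\chi)$ and $p\nmid N$, then the $n$-th coefficient of $g|T(p^2)$ is
\begin{equation}\label{id:HeckeH}
 c(p^2n)+\chi(p)\leg{(-1)^kn}{p}p^{k-1}c(n)+\chi(p)^2p^{2k-1}c(n/p^2).
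\end{equation}
On forms of half-integral weight, $T(p^2)$ always means this operator. We need the following standard facts (see \cite[\S\S1, 3]{Sh} and \cite[Lemmas 7 and 8]{SS}).
\begin{itemize}
\item[(H1)] The space $M_{k+\frac12}(N,\chi)$ has a basis with coefficients in the ring of integers of a number field.
\item[(H2)] If $4p\mid N$, then $\sum c(pn)q^n\in M_{k+\frac12}(N,\chi\chi_p)$. If $\psi$ is a real Dirichlet character modulo $m$, then $\sum\psi(n)c(n)q^n\in M_{k+\frac12}(Nm^2,\chi)$.
\item[(H3)] If $g\neq0$ and $c(n)=0$ for all $n$ prime to $p$, then $4p\mid N$ and $g(\tau/p)\in M_{k+\frac12}(N/p,\chi\chi_p)$.
\end{itemize}
These operations preserve cusp forms. By \eqref{id:HeckeH} they commute with the Hecke operators at the primes not dividing the levels involved.

\begin{lemma}\label{lem:scalar}
Let $N$ be the level of $L$ and put $N_1=4N^2$. For $\phi\in J_{w,L}$, $\mu\in L^\sharp/L$ and a Dirichlet character $\psi$ modulo $N$, set
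\[
 g_{\phi,\mu,\psi}(\tau):=\sum_{u\in(\Z/N\Z)^\times}\psi(u)h_{u\mu}(N_1\tau).
\]
Then $g_{\phi,\mu,\psi}\in M_{k+\frac12}(N_1^2,\psi\chi_L)$, where $\chi_L=\chi_{(-1)^w2\det L}$, and it is a cusp form if $\phi$ is. Moreover,
$g_{\phi,\mu,\psi}|T(p^2)=\psi(p)\,g_{\phi|T(p),\mu,\psi}$ for $p\nmid N$.
\end{lemma}

\begin{proof}
Let $j(\gamma,\tau)$ be the theta multiplier, and let $\gamma=\left(\begin{smallmatrix}a&b\\c&\delta\end{smallmatrix}\right)\in\SL_2(\Z)$ with $b\equiv c\equiv0\bmod 2N$. By the theta transformation formula \cite[Prop.~2.1]{Sh}, $\gamma$ carries $\theta_\mu$ to $\chi_{2\det L}(\delta)j(\gamma,\tau)^r\theta_{a\mu}$, up to the usual exponential factor in $z$. Since $c\tau+\delta=\chi_{-4}(\delta)j(\gamma,\tau)^2$, we obtain
\[
 h_\mu(\gamma\tau)=\chi_L(\delta)j(\gamma,\tau)^{2k+1}h_{a\mu}(\tau).
\]
As $N_1$ is a square, the substitution $\tau\mapsto N_1\tau$ preserves the theta multiplier. This gives the first assertion. For the second, replace $\mu$ by $u\mu$ in \eqref{id:HeckeJ}, multiply by $\psi(pu)$ and sum over $u$. The result is \eqref{id:HeckeH} with $n=N_1D$ and $\chi=\psi\chi_L$.
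\end{proof}

\subsection{Jacobi forms of index $D_r$}
We return to the notation of \S\ref{ss:iso}. For $\phi\in J_{w,D_r}$ put
\[
 g_\phi:=h_{v_1}(8\tau)=\sum_{N\equiv s\ (8)}A_\phi(N)q^N .
\]
We have $pv_1\equiv\leg{-4}{p}v_1\bmod D_r$ and $C_\phi(D,-\mu)=(-1)^wC_\phi(D,\mu)$. So \eqref{id:HeckeJ} becomes
\begin{equation}\label{id:HeckeD}
 g_{\phi|T(p)}=\leg{-4}{p}^w g_\phi|T(p^2),
\end{equation}
where $T(p^2)$ is taken with trivial character. We define $\xi$, its weight $\kappa$, and a level $N_0$ by
\[
 (\xi,\kappa,N_0):=\begin{cases}
 \bigl(\eta(8\tau)^3,\ \frac32,\ 1\bigr),&\text{if $w$ is odd},\\[2pt]
 \bigl(\eta(16\tau)^2/\eta(8\tau),\ \frac12,\ 2\bigr),&\text{if $w$ is even}.
 \end{cases}
\]
Thus $\xi=\sum_{n>0\text{ odd}}\leg{-4}{n}nq^{n^2}$ in the first case and $\xi=\sum_{n>0\text{ odd}}q^{n^2}$ in the second. Recall that the ring of modular forms on $\Gamma_0(2)$ is the polynomial ring in
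\[
 E_2^{(2)}=1+24q+\cdots\qquad\text{and}\qquad F_4:=\eta(2\tau)^{16}/\eta(\tau)^8=q+\cdots .
\]
We have $\xi^8=\Delta(8\tau)$ or $F_4(8\tau)$, respectively.

\begin{lemma}\label{lem:structure}
The map $\phi\mapsto g_\phi$ is a bijection from $J_{w,D_r}$ onto
\[
 \{\xi^sP(8\tau) : P\in M_{k+\frac12-s\kappa}(N_0)\}.
\]
In particular, $g_\phi\in M_{k+\frac12}(64)$, and $J_{w,D_r}(\Z)$ is a lattice of full rank in $J_{w,D_r}$.
\end{lemma}

\begin{proof}
For odd $w$ this is \cite[Prop.~5.2]{Ha}. Let $w$ be even, and put $\Theta_j=\prod_{i=1}^r\vartheta_j(\tau,z_i)$ for $j=2,3,4$, where the $\vartheta_j$ are Jacobi's even theta functions. Then $\Theta_2=\theta_{v_1}+\theta_{-v_1}$, while $\Theta_3$ and $\Theta_4$ are the sum and the difference of the other two $\theta_\mu$. Hence $\phi=\sum_jf_j(\tau)\Theta_j$ with $f_2=h_{v_1}$.

The group $\SL_2(\Z)$ permutes the three summands transitively, and the stabilizer of $j=2$ is $\Gamma_0(2)$. So $f_2$ determines $\phi$. The function $\vartheta_2(\tau,0)^s\Theta_2$ is a Jacobi form of weight $4$ on $\Gamma_0(2)$. Therefore $P=f_2/\vartheta_2(\tau,0)^s$ transforms with weight $w-4=k+\frac12-\frac s2$ under $\Gamma_0(2)$. It is holomorphic, also at the cusps, because $f_2=O(q^{s/8})$ and $\vartheta_2(\tau,0)$ vanishes only at $\infty$. Conversely, for $P\in M_{w-4}(2)$ the trace of $P\,\vartheta_2(\tau,0)^s\Theta_2$ to $\SL_2(\Z)$ is a Jacobi form with $f_2=P\,\vartheta_2(\tau,0)^s$. Since $\vartheta_2(8\tau,0)=2\xi$, the lemma follows.
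\end{proof}

\section{Modular forms of half-integral weight modulo $2$}\label{sec:mod2}

We fix an isomorphism $\C\cong\overline{\Q}_2$. By (H1), the coefficients of a form $g\neq0$ lie in a finite extension of $\Q_2$ and have bounded denominators. Let $\ord_2(g)$ be the minimum of their valuations. If $\ord_2(g)\ge0$, we write $\bar g\in\overline{\F}_2[[q]]$ for the reduction. We denote by $U_p$ and $V_p$ the operators which send $\sum c(n)q^n$ to $\sum c(pn)q^n$ and $\sum c(n)q^{pn}$.

\subsection{Reduction to integral weight}

\begin{lemma}\label{lem:reduction}
Let $M$ be odd, and let $g\in M_{k+\frac12}(2^bM,\chi)$ satisfy $\ord_2(g)\geq0$.
\begin{itemize}
\item[(i)] The series $\bar g$ is the reduction of a form $G$ of even weight on $\Gamma_0(2M)$ whose character has odd order and reduces to $\bar\chi$. If $g$ is a cusp form, so is $G$. If $M=1$, then $\bar g\in\overline{\F}_2[\bar\Delta]$.
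\item[(ii)] For $p\nmid2M$ we have $\overline{g|T(p^2)}=\bar g|T_p^2$, where $T_p=U_p+\bar\chi(p)V_p$ is the Hecke operator of integral weight modulo $2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The coefficients of $\bar g$ and the values of $\bar\chi$ lie in a finite field $\F_{2^f}$. Choose a multiple $e\geq b$ of $f$ such that $\chi'=\chi^{2^e}$ has odd order. Then $\chi'$ is defined modulo $M$ and reduces to $\bar\chi$. The form $g^{2^e}$ has even weight, level $2^bM$ and character $\chi'$, and its reduction is $\bar g|V_2^e$. The operator $U_2$ lowers the level $2^cM$ to $2^{c-1}M$ for $c\ge2$ \cite[Lemma~1]{Li}, and it preserves the level $2M$. So we may take $G=g^{2^e}|U_2^e$.

If $M=1$, then $G$ is a polynomial in $E_2^{(2)}$ and $F_4$. The coefficients of this polynomial are integral, since the monomials of a given weight have leading terms $1,q,q^2,\dots$. Now $E_2^{(2)}\equiv1$ and $F_4\equiv\Delta$ modulo $2$.

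(ii) The $n$-th coefficient of $\bar g|T_p^2$ is
\[
 \bar c(p^2n)+\bar\chi(p)\,m_n\,\bar c(n)+\bar\chi(p)^2\,\bar c(n/p^2),
\]
where $m_n=2$ if $p\mid n$ and $m_n=1$ otherwise. This is the reduction of \eqref{id:HeckeH}.
\end{proof}

\subsection{The case of $2$-power level}
Here $\bar\chi=1$. Recall that $\bar\Delta=\sum_{n>0\text{ odd}}q^{n^2}$, so that $\bar\Delta^j$ is supported on the exponents $\equiv j\bmod 8$. Let $\mathcal F$ be the $\overline{\F}_2$-span of the odd powers of $\bar\Delta$.

\begin{theorem}[Nicolas--Serre \cite{NS1,NS2}]\label{thm:NS}
For odd $j$ and an odd prime $p$, the series $\bar\Delta^j|T_p$ is a linear combination of the $\bar\Delta^i$ with $i$ odd and $i<j$. The common kernel of $T_3$ and $T_5$ on $\mathcal F$ is spanned by $\bar\Delta$.
\end{theorem}

\begin{prop}\label{prop:key}
Let $s\in\{1,3,5,7\}$. Then $\bar\Delta^s|T_p^2=0$ for all odd primes $p$. Suppose that $g\in M_{k+\frac12}(2^b,\chi)$ is supported on the exponents $\equiv s\bmod8$ and that $\ord_2(g)=0$. Then there is a monomial $T$ in $T(3^2)$ and $T(5^2)$ such that $\overline{g|T}$ is a non-zero multiple of $\bar\Delta^s$.
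\end{prop}

\begin{proof}
The operator $T_p^2$ preserves the support modulo $8$. So $\bar\Delta^s|T_p^2$ is a combination of the $\bar\Delta^i$ with $0<i<s$ and $i\equiv s\bmod8$, and it is zero.

Let $Y$ be the common kernel of $T_3^2$ and $T_5^2$ on $\mathcal F$. The kernel of an operator of square zero has at least half the dimension of the space. By Theorem~\ref{thm:NS} we get
\[
 \dim Y\le2\dim(Y\cap\ker T_3)\le4\dim(Y\cap\ker T_3\cap\ker T_5)=4.
\]
Hence $\bar\Delta,\bar\Delta^3,\bar\Delta^5,\bar\Delta^7$ form a basis of $Y$.

By Lemma~\ref{lem:reduction}(i) and the support condition, $\bar g$ is a non-zero element of $\mathcal F$. The commuting operators $T_3^2$ and $T_5^2$ lower the degree in $\bar\Delta$. So some monomial in them, possibly $1$, sends $\bar g$ to a non-zero element of $Y$. This element is supported on the class of $s$, hence it is a multiple of $\bar\Delta^s$. We conclude by Lemma~\ref{lem:reduction}(ii).
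\end{proof}

\begin{lemma}\label{lem:P}
Let $d\equiv s\bmod8$ be positive and squarefree, where $s\in\{1,3,5,7\}$. Then $q^d$ occurs in $\bar\Delta^s$ if and only if $d\in\PP$.
\end{lemma}

\begin{proof}
We have $\bar\Delta^2=\bar\Delta|V_2$. So the coefficient is the parity of the number $\rho$ of representations of $d$, with positive odd variables, by
\[
 x^2,\qquad x^2+2y^2,\qquad x^2+4y^2,\qquad x^2+2y^2+4z^2
\]
for $s=1,3,5,7$, respectively. In every integral representation of $d$ the variables are odd, as one sees modulo $8$.

The case $s=1$ is clear. For $s=3$ and $s=5$ we have $\rho=\frac12\prod_{p\mid d}(1+\chi(p))$ with $\chi=\chi_{-8}$ and $\chi=\chi_{-4}$, respectively. This is odd exactly when $d$ is prime.

Let $s=7$. The map $(x,y,z)\mapsto(x+2z,x-2z,2y)$ is a bijection from the $8\rho$ integral representations onto the solutions of $X^2+Y^2+Z^2=2d$ with $Z$ even and $X\equiv Y\bmod 4$. These make up one sixth of all solutions, whose number is $12h(-8d)$ by Gauss's theorem. Hence $\rho=h(-8d)/4$.
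\end{proof}

\begin{cor}\label{cor:2power}
Let $g=\sum c(n)q^n\in M_{k+\frac12}(2^b,\chi)$ be an eigenform of $T(3^2)$ and $T(5^2)$. Let $j\ge0$ and $d\in\PP$. If $c(2^jn)\ne0$ for some $n\equiv d\bmod8$, then $c(2^jd)\neq0$.
\end{cor}

\begin{proof}
All characters modulo $8$ are real. By (H2), the series $g'=\sum_{n\equiv d\ (8)}c(2^jn)q^n$ is therefore a non-zero form of $2$-power level with a character, and it is an eigenform of $T(3^2)$ and $T(5^2)$. Scale it so that $\ord_2(g')=0$. By Proposition~\ref{prop:key} its reduction is a non-zero multiple of $\bar\Delta^s$, where $s\equiv d\bmod 8$. Now apply Lemma~\ref{lem:P}.
\end{proof}

\subsection{The case of arbitrary level}

\begin{prop}\label{prop:general}
For every odd $M$ there is a constant $B(M)$ with the following property. Let $k\geq1$, $N=2^bM$, and let $g=\sum c(n)q^n\in S_{k+\frac12}(N,\chi)$ be a non-zero eigenform of all $T(p^2)$ with $p\nmid N$. Then $c(tn)\ne0$ for some $t\mid N$ and some $n\le B(M)$.
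\end{prop}

\begin{proof}
Let $p\mid N$, and let $p^j$ be the largest power of $p$ dividing all exponents of $g$. By (H3) we have $p^j\mid N$, and $g(\tau/p^j)$ has level $N$. We remove from $g(\tau/p^j)$ the terms whose exponent is divisible by $p$. By (H2) the result is a non-zero eigenform of level $Np^2$. This step changes the level only at $p$. Carrying it out for each $p\mid N$, we find $t\mid N$ such that $\sum_{(n,N)=1}c(tn)q^n$ is a non-zero eigenform of level $N^3$. After replacing $M$ by $M^3$, we may thus assume that $g$ is supported on the integers prime to $2M$, and we must find a non-zero $c(n)$ with $n$ bounded in terms of $M$.

Let $\ord_2(g)=0$. The eigenvalues $\lambda_p$ are then integral, and we let $a_p\in\overline{\F}_2$ be the square root of $\bar\lambda_p$. By Lemma~\ref{lem:reduction}, $\bar g$ is the reduction of a cusp form $G$ of integral weight and level $2M$, and
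\begin{equation}\label{id:square}
 \bar g\,|\,(T_p-a_p)^2=0\qquad\text{for all }p\nmid2M.
\end{equation}
In particular, $(a_p)_p$ is a system of Hecke eigenvalues modulo $2$ of level $2M$.

Only finitely many such systems occur in all weights together (cf.\ \cite{AS}). Indeed, $\Gamma_1(4M)$ and its Hecke correspondences of odd determinant act on $\mathrm{Sym}^j(\overline{\F}_2^{\,2})$ through upper unipotent matrices. By the Eichler--Shimura isomorphism and d\'evissage, every system therefore occurs in $H^1(\Gamma_1(4M),\overline{\F}_2)$. There are also only finitely many $\bar\chi$. So we may fix $(a_p)_p$ and $\bar\chi$, with values in a finite field.

The numbers $a_p$ and $\bar\chi(p)$ are the traces and determinants of Frobenius elements in a two-dimensional Galois representation unramified outside $2M\infty$. Let $R$ be the universal deformation ring, unramified outside $2M\infty$, of its determinant in the sense of Chenevier. This ring is Noetherian, and it is topologically generated by the universal traces and determinants \cite[Props.~3.3 and 3.7]{Ch}. Let $t_p,\delta_p\in R$ be their values at a Frobenius element at $p$. By Chebotarev's theorem, the elements $t_p-a_p$ and $\delta_p-\bar\chi(p)$ generate the maximal ideal of $R/2R$. Hence
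\[
 \bar R:=(R/2R)\big/\bigl((t_p-a_p)^2,\ \delta_p-\bar\chi(p)\ :\ p\nmid2M\bigr)
\]
is a finite ring. Define $t_n\in\bar R$ for $(n,2M)=1$ by the Hecke recursions. There is a constant $B$ such that every $t_n$ is a linear combination of those with $n\le B$, and $B$ does not depend on the weight.

The Hecke algebra away from $2M$, in the weight of $G$, is reduced. So the Galois representations of the eigenforms define a map from $R$ to its localization at $(a_p)_p$, with $t_p\mapsto T_p$. By \eqref{id:square}, $R$ acts on $\bar g$ through $\bar R$. Since $\bar c(n)$ is the first coefficient of $\bar g|t_n$, the vanishing of $c(n)$ for all $n\le B$ would force $\bar g=0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:lattice}}\label{sec:main}

We first justify the definition of $S_d$. The space $\MM_{k,r}$ has a basis of eigenforms $f$ with $a_f(1)=1$ whose systems of eigenvalues at the odd primes are distinct. An element of $\MM_{k,r}$ is therefore determined by its coefficients of odd index. By \eqref{id:Ha}, $J_{w,D_r}$ has a corresponding basis of eigenforms. If $\phi$ corresponds to $f$, then \eqref{id:HeckeD} and the usual Euler product show that \eqref{id:lift} equals $A_\phi(d)a_f(n)$ (cf.\ \cite[\S9]{Ha}). Hence $S_d$ is well defined, $S_d(\phi)=A_\phi(d)f$, and $S_d$ commutes with the Hecke operators. By linearity,
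\begin{equation}\label{id:coefficient}
 a_{S_d(\phi)}(n)=A_{\phi|T(n)}(d)\qquad(\phi\in J_{w,D_r},\ n\text{ odd}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $d\in\PP$ and $\phi\neq0$. We claim that
\begin{equation}\label{id:isometry}
 \min_{n\text{ odd}}\ \ord_2 a_{S_d(\phi)}(n)=\ord_2(g_\phi).
\end{equation}
By Lemma~\ref{lem:structure} we have $g_\phi\ne0$, and we may assume that $\ord_2(g_\phi)=0$. The left-hand side is then non-negative by \eqref{id:lift}. By Proposition~\ref{prop:key} and \eqref{id:HeckeD}, there is a monomial $T$ in $T(3)$ and $T(5)$ such that $\bar g_{\phi|T}$ is a non-zero multiple of $\bar\Delta^s$. By Lemma~\ref{lem:P}, $A_{\phi|T}(d)$ is a unit. As $T$ is a $\Z$-linear combination of the $T(n)$, one of the numbers \eqref{id:coefficient} is a unit. This proves \eqref{id:isometry}.

In particular $S_d$ is injective, and by \eqref{id:Ha} it is bijective. It maps $J_{w,D_r}(\Q)$ into $\MM_{k,r}(\Q)$. The first space has dimension $\dim_\C J_{w,D_r}$ over $\Q$ by Lemma~\ref{lem:structure}, and the second has at most this dimension. So $S_d$ is a bijection between them. By \eqref{id:isometry} it identifies the two $\Z_{(2)}$-lattices.

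(ii) By Proposition~\ref{prop:key} there is $\phi\in J_{w,D_r}(\Z_{(2)})$ with $\bar g_\phi=\bar\Delta^s$, and then every $\bar g_{\phi|T(n)}$ is a multiple of $\bar\Delta^s$. If $d\notin\PP$, Lemma~\ref{lem:P} and \eqref{id:coefficient} give $S_d(\phi)\in2\MM_{k,r}(\Z_{(2)})$. So $S_d$ is not injective modulo $2$. The two lattices have the same rank by (i), hence $S_d$ is not surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $\phi$ be a Hecke eigenform. The forms $g_{\phi,\mu,\psi}$ of Lemma~\ref{lem:scalar} are eigenforms whose level $N_1^2$ depends only on $L$, and their average over $\psi$ is $h_\mu(N_1\tau)$.

(i) If $\phi\neq0$ is a cusp form, one of the $g_{\phi,\mu,\psi}$ is a non-zero cusp form, and Proposition~\ref{prop:general} bounds its first exponent in terms of $L$. This gives $B(L)$. The common kernel of the lifts with $D\le B(L)$ is stable under the Hecke operators. It contains no non-zero eigenform, so it is zero.

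(ii) Now $N_1$ is a power of $2$. For some $\psi$ the exponent $2^jN_1n$ occurs in $g_{\phi,\mu,\psi}$. By Corollary~\ref{cor:2power} the exponent $2^jN_1d$ occurs as well, and the assertion follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:odd}}\label{sec:odd}

We fix $\ell$, $r$ and the class of $k$ modulo $\ell-1$. This fixes the parity of $w$, and hence $\xi$, $\kappa$ and $N_0$. For $k\geq2$ in this class let $\GG_k\subset\F_\ell[[q]]$ be the space of reductions of the $g_\phi$ with $\phi\in J_{w,D_r}(\Z_{(\ell)})$. By \eqref{id:HeckeD}, the Hecke operators act on $\GG_k$ by formulas independent of $k$, and $T(\ell)$ acts as $\pm U_\ell^2$. Let $\Pi_i$ be the operator which keeps the terms whose exponent is divisible by $\ell^i$. It commutes with $T(p)$ for $p\ne\ell$.

\begin{lemma}\label{lem:Pi}
Fix $k$. For all large $K\equiv k\bmod(\ell-1)$, the space $\GG_K$ contains $\GG_k$, $\Pi_1\GG_k$ and $\Pi_2\GG_k$.
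\end{lemma}

\begin{proof}
If $K-k\ge4$, the Eisenstein series $E_{K-k}$ is congruent to $1$ modulo $\ell$. So $\GG_k\subset\GG_K$ by Lemma~\ref{lem:structure}.

Let $g=g_\phi$ be $\ell$-integral, and choose $0<t<8$ with $s+\ell^it\equiv0\bmod8$. Then $g\,\xi^{\ell^it}=P(8\tau)$, where $P\in M_j(N_0)$ has no constant term and $j=k+\frac12+\ell^it\kappa$. The form $P|T_\ell^i$ has no constant term either. Hence $(P|T_\ell^i)(8\tau)=\xi^8P_1(8\tau)$ with an $\ell$-integral form $P_1$ of level $N_0$. Modulo $\ell$ we have $T_\ell\equiv U_\ell$ and $\xi^{\ell^it}\equiv\xi^t|V_\ell^i$. It follows that
\[
 g|U_\ell^i\equiv\xi^{8-t}P_1(8\tau),\qquad
 \Pi_ig\equiv\bigl(\xi^{8-t}P_1(8\tau)\bigr)^{\ell^i}\pmod\ell .
\]
Since $\ell^i(8-t)\equiv s\bmod8$, the last form reduces into $\GG_{k+(\ell^i-1)j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
We shall choose one auxiliary $k$ in the fixed class and prove the theorem for all $K$ as in Lemma~\ref{lem:Pi}. This suffices, as there are finitely many classes.

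Suppose that the two Hecke modules are isomorphic for such a $K$. Let $\T$ be the ring generated by the $T(p)$, $p$ odd, on $\MM_{K,r}$. The pairing $(f,T)\mapsto a_{f|T}(1)$ identifies $\MM_{K,r}(\Z_{(\ell)})$ with $\mathrm{Hom}(\T,\Z_{(\ell)})$. Hence $\GG_K\cong\mathrm{Hom}(\T,\F_\ell)$, and the submodule of $\GG_K$ killed by a maximal ideal is simple or zero. Put
\[
 X_0:=(1-\Pi_1)\GG_k,\qquad X_1:=(\Pi_1-\Pi_2)\GG_k .
\]
These are Hecke submodules of $\GG_K$, both killed by $T(\ell)$, and $X_0\cap X_1=0$. So no maximal ideal lies in the support of both. Consequently there is a polynomial $T$ in the $T(p)$ with $p\ne\ell$ which acts as $1$ on $X_0$ and as $0$ on $X_1$.

Let $g\in\GG_k$. For every $i\geq0$, the series $g|T(\ell)^iT$ agrees with $g|T(\ell)^i$ at the exponents prime to $\ell$, and it has no exponent exactly divisible by $\ell$. Thus $g|T$ is the part of $g$ supported on the exponents of even $\ell$-adic valuation. We have shown:
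\begin{itemize}
\item[$(*)$] For $g\in\GG_k$, the parts of $g$ supported on the exponents of even and of odd $\ell$-adic valuation both lie in $\GG_k$.
\end{itemize}

For large $k$, the space $\GG_k$ has a basis with leading terms $q^s,q^{s+8},\dots,q^m$. Its last member is the reduction of $\xi^mE(8\tau)$. Here $E=1+e_1q+\cdots$ is the normalized form of level $N_0$ of weight $0,4,6,8,10$ or $14$ if $N_0=1$, and of weight $0$ or $2$ if $N_0=2$. We have
\[
 \xi^mE(8\tau)=q^m+(\alpha m+e_1)q^{m+8}+\cdots,
\]
where $\alpha=-3$ for odd $w$ and $\alpha=1$ for even $w$. Replacing $k$ by $k+8\kappa(\ell-1)$ keeps $E$ and replaces $m$ by $m+8(\ell-1)$. So we can prescribe $m$ modulo $\ell^2$.

Assume first that $\ell\nmid\alpha$. Then $e_1$ and $e_1-8\alpha$ are not both divisible by $\ell$. Hence we can choose $k$ so that $\ell$ exactly divides one of $m$ and $m+8$, and $\ell\nmid\alpha m+e_1$. By $(*)$, the space $\GG_k$ contains a series with leading exponent $m+8$. This contradicts the description of its basis.

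It remains to treat $\ell=3$ and odd $w$. Choose $k$ with $m\ge s+64$. The leading exponents then cover all classes modulo $9$, so $X_0$ and $X_1$ are non-zero. Up to twist, every system of eigenvalues modulo $3$ of level $2$ occurs in weight at most $4$ \cite[Thm.~3.4]{Ed}, where there are no cusp forms. So it is given by $1+p$ for $p>3$, a system which twisting does not change. Hence at most one maximal ideal of $\T$ contains $3$ and $T(3)$, and the supports of $X_0$ and $X_1$ meet. This is again a contradiction.
\end{proof}

\section{Central values}\label{sec:L}

\subsection{Waldspurger's theorems}
Let $\pi$ be the cuspidal representation of $\mathrm{PGL}_2$ over $\Q$ attached to a newform of weight $2k$. We recall the results of \cite{Wa80,Wa91} that we need (see also the summary in \cite[\S3]{BM}). To $\pi$ belongs a space $\mathcal A(\pi)$ of cusp forms on the metaplectic group with the following properties.
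\begin{itemize}
\item[(W1)] $\mathcal A(\pi)$ is a multiplicity-free sum of irreducible representations $\sigma=\otimes\sigma_v$. If $\pi_v$ is a principal series, then $\sigma_v$ is the corresponding genuine principal series. If $\pi_v$ is square-integrable, there are two possibilities for $\sigma_v$. Two constituents differ at an even number of places.
\item[(W2)] For $a\in\Q^\times$, the $a$-th Fourier coefficient is non-zero on $\mathcal A(\pi)$ if and only if $L(\frac12,\pi\otimes\chi_a)\neq0$.
\item[(W3)] If $\pi\otimes\chi_a$ has root number $+1$, then $L(\frac12,\pi\otimes\chi_{a'})\ne0$ for some $a'$ such that $a'/a$ is positive and is a square in $\Q_2$ (\cite[Thm.~4]{Wa91}; see also \cite{FH}).
\end{itemize}
We call $\sigma$ holomorphic if $\sigma_\infty$ is a lowest weight module. The lowest weight vectors of $\sigma$ then form a space $X(\sigma)$ of classical cusp forms of weight $k+\frac12$, on which the metaplectic cover of $\SL_2(\Q)$ acts irreducibly. For $a>0$, the $a$-th Fourier coefficient is non-zero on $\sigma$ exactly when $\sigma$ is holomorphic and $q^a$ occurs in some member of $X(\sigma)$.

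A member of $X(\sigma)$ lying in $S_{k+\frac12}(N,\chi)$ is an eigenform of the $T(p^2)$ with $p\nmid N$. Conversely, an eigenform with trivial character and with the eigenvalues of a newform $f$ lies in $\mathcal A(\pi_f\otimes\chi_{-4}^k)$.

If $g\in X(\sigma)$ is a form on $\Gamma(N)$, then $g(N^2\tau)$ is a sum of forms on $\Gamma_0(N^3)$ with characters, and these also lie in $X(\sigma)$. We refer to them as the components of $g$.

\subsection{Proof of Theorem~\ref{thm:L} and Corollary~\ref{cor:even}}

\begin{proof}[Proof of Theorem~\ref{thm:L}]
(i) Let $d\in\PP$ be the odd part of $|D|$. The representation $\pi:=\pi_f\otimes\chi_{D/d}$ is unramified at the odd primes, and $\pi\otimes\chi_d$ has root number $+1$. By (W3) and (W2), there are a holomorphic $\sigma\subset\mathcal A(\pi)$ and $a'>0$ with $a'/d\in\Q_2^{\times2}$ such that $q^{a'}$ occurs in $X(\sigma)$.

By (W1), $\sigma$ is unramified at the odd primes. So $X(\sigma)$ contains a non-zero form $g_0$ on some $\Gamma(2^c)$, and it is spanned by the translates of $g_0$. Every element of $\SL_2(\Q)$ is a product of an element of $\SL_2(\Z)$ and an upper triangular matrix. Hence some $\SL_2(\Z)$-translate of $g_0$ has an exponent in $a'\Q^{\times2}$. This translate is again a form on $\Gamma(2^c)$, and one of its components $g$ has such an exponent.

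This exponent has the shape $2^jn$ with $j$ even and $n\equiv d\bmod8$. By Corollary~\ref{cor:2power}, $q^{2^jd}$ occurs in $g$. By (W2) we conclude that $L(\frac12,\pi\otimes\chi_d)\ne0$, which is the assertion.

(ii) Twisting by a negative fundamental discriminant in which all primes dividing $2M$ split changes the root number. By (W3) and (W2), $\mathcal A(\pi)$ therefore has a holomorphic constituent $\sigma$ for $\pi=\pi_f$ or for $\pi=\pi_f\otimes\chi_{-4}$.

For $p\mid M$, the representation $\pi_p$ is either induced from a character of bounded conductor, or it is one of finitely many square-integrable representations. For $p\nmid2M$ it is unramified. By (W1), $X(\sigma)$ thus contains a non-zero form on $\Gamma(2^cM_1)$ for some $c$, where $M_1$ is odd and depends only on $M$. By Proposition~\ref{prop:general}, a non-zero component of this form has an exponent $a$ whose squarefree part is at most $2M_1B(M_1^3)$. By (W2) we have $L(\frac12,\pi\otimes\chi_a)\neq0$.
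\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:even}]
Let $\phi$ be an eigenform corresponding to $f$. The series
\[
 g=\sum_\mu h_\mu(8\tau)=\sum_N A(N)q^N
\]
is an eigenform in the plus space of level $8$, and $S_{d_0}(\phi)=A(d_0)f$ by \cite[Prop.~6.3 and \S9]{Ha}. So we must show that $A(d_0)\neq0$. Put $D=(-1)^kd_0$. For the Eisenstein series, $A(d_0)$ is a non-zero multiple of $L(1-k,\chi_D)$ by \cite[\S9]{Ha}, and this value is non-zero.

Let $\phi$ be a cusp form and put $\pi=\pi_f\otimes\chi_{-4}^k$. Since $\pi$ is unramified at the odd primes, $\mathcal A(\pi)$ has only one holomorphic constituent $\sigma$ by (W1), and $g\in X(\sigma)$.

Suppose that $A(d_0)=0$. Then $S_{d_0}(\phi)=0$, so $A(d_0m^2)=0$ for all integers $m\geq1$. By the plus condition, $g$ has no exponent in $d_0\Q^{\times2}$. The same holds for each $h_\mu(8\tau)$, which is a multiple of the restriction of $g$ to a class modulo $8$. The span of these functions is stable under a conjugate of $\SL_2(\Z)$, and this conjugate acts transitively on the cusps. As in the proof above, it follows that $q^{d_0}$ does not occur in $X(\sigma)$. Hence $L(f\otimes\chi_D,k)=0$ by (W2).

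On the other hand, $f$ has level $1$ or $2$, and $\chi_D$ is ramified at $2$. So the local root number of $f\otimes\chi_D$ at each prime $p$ is $\chi_{D,p}(-1)$, and the global root number is $(-1)^k\operatorname{sgn}(D)=+1$. This contradicts Theorem~\ref{thm:L}(i).
\end{proof}

\end{document}
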